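# Critical dynamics of the random field Ising model on expanders

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the critical behavior of the random field Ising model, and of its Glauber dynamics, on $d$-regular expanders with $n$ vertices, including random regular graphs. We treat weak fields for every $d\ge3$. For large $d$ we also treat strong fields, up to a tri-critical point. On the critical curve the magnetization is of order $n^{5/6}$ and evolves on the time scale $n^{1/3}$. We prove a quenched path-space moderate deviation principle that reaches this scale, where the disorder enters the drift as a frozen Gaussian variable. We also find the limit law of the relaxation time. With positive probability, part of the critical window has activated dynamics: the logarithm of the relaxation time is of order $n^{1/3}$.

*Keywords:* moderate deviations · random field Ising model · expander graphs · finite-size scaling · critical slowing down · tri-critical point

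## 1 Introduction

At the critical point of a ferromagnet, the total spin has anomalous fluctuations and moves much more slowly than a single spin. A quenched random field modifies both effects. This is well understood for the random field Curie–Weiss model. Its critical magnetization is of order $n^{5/6}$ and depends on the sample [AP], and static moderate deviations are known [LM]. Collet and Dai Pra [CD] showed that the disorder dominates the critical dynamics. Collet and Kraaij [CK] proved path-space moderate deviation principles on the critical curve and at the tri-critical point, on scales where the fluctuations of the field are negligible. The dynamical results use the complete graph in an essential way, since there a finite family of empirical averages is a Markov process.

On a graph of bounded degree there is no such reduction. Without a field, the model on locally tree-like graphs was solved in [DM]. Its dynamics mixes in polynomial time at the tree uniqueness threshold [CCYZ], and the critical magnetization of random regular graphs was recently shown to have a limit law on the scale $n^{3/4}$ [PS]. With a random field, the phase diagram on the tree is studied in [Br, BRZ], and finite-size corrections are computed non-rigorously in [LMPRR]. The mixing results of [EEGP, Ha] require spatial mixing or strong disorder, and so stay away from criticality. To our knowledge, no limit theorem for the critical magnetization, static or dynamic, was available for a random field Ising model on regular graphs of fixed degree.

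We obtain such theorems on expanders. Our main findings are the following.

- The transition in a weak field is continuous for every $d\geq3$. It takes place strictly beyond the tree uniqueness threshold. For large $d$, the critical curve and the tri-critical point of the Curie–Weiss model persist.
- The magnetization, although not Markovian, satisfies a path-space moderate deviation principle. The range of scales includes the scale of the disorder, which is not covered in [CK] even for the complete graph. On that scale the limiting motion is $\dot x=Z-x^3$, with $Z$ a standard Gaussian that depends only on the field.
- At criticality the relaxation time is of order $n^{1/3}|Z|^{-2/3}$. On the low-temperature side of the critical window it is $\exp(\Theta(n^{1/3}))$ with positive probability. This is a finite-size form of the activated scaling predicted by Villain and Fisher [Vi, Fi].

The key estimate is an infrared bound that holds for arbitrary fields (Lemma 3.1). It shows that the magnetization is the only slow mode, even slightly beyond the uniqueness threshold.

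Several tools are borrowed. The Gaussian decomposition behind our log-Sobolev inequality comes from [BB], see also [CE], and its use on the complement of the constant vector comes from [BBD]. We use Weitz's tree [We, ZLB], the Hessian of the Bethe free energy (see [WF]), and differentiation of a Langevin dynamics in the spirit of [HS]. The projection on the slow mode combines perturbed test functions [PSV, CK] with the Feynman–Kac estimates of non-gradient hydrodynamics [KL].

The results have two limitations. Strong fields are covered only for large degree. Moreover, the critical window is centered at a deterministic point $\beta_n$ that depends on the graph. In the weak field case we prove that $\beta_n$ converges to the transition point, but we do not estimate the rate.

Section 2 states the results. Section 3 expands the free energy, Section 4 proves the moderate deviation principle, and Section 5 treats the relaxation time. Appendix A contains two regularity estimates.

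## 2 Model and main results

### 2.1 Notation and definitions

We write $\|\cdot\|_p$ for the $\ell^p$ norm on $\mathbb R^n$ and for the associated operator norm. The all-ones vector is $\mathbf 1$, and $\Pi$ is the orthogonal projection on $\mathbf 1^\perp$.

Let $\sigma^i$ be the configuration $\sigma\in\{-1,1\}^n$ with spin $i$ flipped. For a function $F$, set $\nabla_iF=F(\sigma^i)-F(\sigma)$ and $D_iF=-\frac12\sigma_i\nabla_iF$, and define
$$|F|_1=\max_i\|D_iF\|_\infty,\qquad |F|_2=\max_i\sum_{j\ne i}\|D_jD_iF\|_\infty,\qquad \mathcal D_\nu(F)=\sum_i\nu\big((\nabla_iF)^2\big).$$
Large deviation principles (LDPs) are understood as in [DZ]. The constants $c,C>0$ do not depend on $n$, which is always large enough. The symbol $\asymp$ means equality up to such constants.

### 2.2 Microscopic and macroscopic description of the model

Let $G_n$ be a simple $d$-regular graph on $n$ vertices, with $d$ fixed and adjacency matrix $A$. Let $h_i=B\eta_i$, where $0\le B\le1$ and the $\eta_i$ are i.i.d. The Gibbs measure and the generator of the dynamics are
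$$\mu(\sigma)\propto e^{\frac\beta2\sigma\cdot A\sigma+h\cdot\sigma},\qquad LF=\sum_ic_i\nabla_iF,\qquad c_i(\sigma)=\sqrt{\mu(\sigma^i)/\mu(\sigma)} .$$
We denote by $\mathcal E$ the Dirichlet form, by $t_{\rm rel}$ the inverse spectral gap, and by $M=\sum_i\sigma_i$ the magnetization. The tree uniqueness threshold is $\beta_u=\operatorname{artanh}\frac1{d-1}$. We consider two settings.

**Setting I (any degree).** We have $d\ge3$, and $A\le d-\gamma$ on $\mathbf 1^\perp$ for some $\gamma>0$. For every $r$, only $o(n)$ vertices have a cycle in their $r$-neighborhood. The law of $\eta_i$ is symmetric, non-degenerate and supported in $[-1,1]$.

**Setting II (large degree).** We have $\|A\Pi\|_2\le\varepsilon d$ for a small $\varepsilon$, and $\eta_i=\pm1$ with equal probability.

With high probability, random regular graphs satisfy Setting I for all $d\ge3$, and Setting II for large $d$ [Fr].

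As macroscopic variable we use a slightly blurred magnetization. Let $\lambda\asymp1$ be the auxiliary constant fixed in Section 3.1. Given $\sigma\sim\mu$, let $y$ be Gaussian with mean $M/n$ and variance $1/(\lambda n)$. Write $p(y)\propto e^{-nV(y)}$ for the density of $y$, and $\nu_y$ for the law of $\sigma$ given $y$. Then
$$V'(y)=\lambda\big(y-\nu_y(M)/n\big).\tag{2.1}$$
The average $\bar V'=\mathbb EV'$ over the field is an odd function.

Let $L_y$ and $\mathcal E_y$ be defined like $L$ and $\mathcal E$, with $\nu_y$ in place of $\mu$. With $P_t=e^{tL_0}$, define the Green–Kubo coefficient
$$s=\frac1n\int_0^\infty\operatorname{Cov}_{\nu_0}(M,P_tM)\,dt,\qquad \bar s=\mathbb Es .$$

**Definition 2.1.** Let $k\in\{3,5\}$. Deterministic parameters $(\beta_n,B_n)$ form a *critical sequence of order $k$* if

- $\bar V^{(j)}(0)=0$ for $1\le j\le k$, and $a_n:=\bar V^{(k+1)}(0)/k!\asymp1$;
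- $y\bar V'(y)\ge c|y|^{k+1}$ for $|y|\le2$.

### 2.3 Main results

We first locate the critical points.

**Theorem 2.2 (Critical curve, weak field).** *In Setting I there is $B_0(d,\gamma)>0$ such that the following holds for $0<B\le B_0$.*

*(a) There is a critical sequence $(\beta_n,B)$ of order $3$. Along it, $\varrho_n:=-a_n^{-1}\partial_\beta\bar V''(0)\asymp1$.*

*(b) The sequence $\beta_n$ converges to some $\beta_c>\beta_u$. For fixed $\beta$ near $\beta_c$, $|M|/n$ converges in probability to a constant $m_*(\beta)$. This constant vanishes for $\beta\le\beta_c$, and $m_*(\beta)\asymp(\beta-\beta_c)^{1/2}$ for $\beta>\beta_c$.*

**Theorem 2.3 (Critical curve and tri-critical point, strong field).** *Let $B_{\rm tc}=\operatorname{arccosh}\sqrt{3/2}$, $0<B<B_{\rm tc}$ and $\delta>0$. In Setting II with $\varepsilon$ small enough, there are*

*(a) a critical sequence $(\beta_n,B)$ of order $3$ with $|d\beta_n-\cosh^2B|\le\delta$;*

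*(b) a critical sequence of order $5$ with $|d\beta_n-\frac32|+|B_n-B_{\rm tc}|\le\delta$.*

Fix one of these sequences, of order $k$. The effective field of the sample is $\zeta_n=-V'(0)$, evaluated at $(\beta_n,B_n)$.

**Theorem 2.4 (Fluctuations of the disorder).** *We have $\varsigma_n^2:=n\operatorname{Var}\zeta_n\asymp1$, and $Z_n:=\sqrt n\,\zeta_n/\varsigma_n$ converges in law to a standard Gaussian $Z$.*

Now let $b_n\to\infty$ with $b_n=O(n^{1/(2k)})$. In Setting I, fix $\kappa\in\mathbb R$ and take $\beta=\beta_n+\kappa/(\varrho_nb_n^2)$. In Setting II, take $\kappa=0$ and $\beta=\beta_n$. We will see that $\bar s\asymp1$. Define
$$r_n=a_nnb_n^{-k-1},\qquad T_n=\frac{\lambda^2\bar s}{a_n}b_n^{k-1},\qquad z_n=\frac{b_n^k\zeta_n}{a_n},$$
$$X=\frac{b_nM}n,\qquad U(x)=\frac{x^{k+1}}{k+1}-\frac{\kappa x^2}2-zx .$$

In Section 3.5 we define sets $\Omega_n$ of fields whose probability tends to one. The next two theorems are quenched. They hold for **every sequence of fields in $\Omega_n$ such that $z_n\to z\in\mathbb R$**, and also along subsequences.

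**Theorem 2.5 (Moderate deviations).** *Suppose that $\sigma(0)$ has a density with respect to $\mu$ whose $L^2(\mu)$ norm is $e^{O(r_n)}$. Let $X_n(t)=X(\sigma(T_nt))$.*

*(a) If $X_n(0)$ satisfies the LDP with speed $r_n$ and good rate function $I_0$, then $X_n$ satisfies the LDP on $D_{\mathbb R}(\mathbb R^+)$ with speed $r_n$ and good rate function*
$$I(x)=I_0(x(0))+\frac14\int_0^\infty\big|\dot x+x^k-\kappa x-z\big|^2dt$$
*for absolutely continuous $x$, and $I(x)=\infty$ otherwise.*

*(b) If $X_n(0)\to x_0$ in probability, then $X_n$ converges in probability, locally uniformly, to the solution of $\dot x=-U'(x)$ with $x(0)=x_0$.*

Examples of admissible initial laws are $\mu$ itself and $\mu$ conditioned on $|X-x_0|\le b_n^{-1/2}$.

**Theorem 2.6 (Equilibrium fluctuations and relaxation time).**

*(a) Under $\mu$, $X$ satisfies the LDP with speed $r_n$ and rate function $U-\min U$. Suppose that $U$ has a unique global minimizer $x_*$, with $U''(x_*)>0$. Then $\sqrt{r_nU''(x_*)}\,(X-x_n)$ is asymptotically standard Gaussian for some $x_n\to x_*$.*

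*(b) If $U$ has a single critical point $x_*$, and $U''(x_*)>0$, then $t_{\rm rel}/T_n\to1/U''(x_*)$.*

*(c) If $U$ has two local minima, then $r_n^{-1}\log t_{\rm rel}$ converges to the depth of the shallower well.*

If $b_n\ll n^{1/(2k)}$, then $z_n\to0$ in probability, and the rate function has the form found in [CK]. The disorder becomes visible for $b_n=(a_n\sqrt n/\varsigma_n)^{1/k}$, because then $z_n=Z_n$. Combining the last three theorems gives the following.

**Corollary 2.7 (Scale of the disorder).** *Take $b_n=(a_n\sqrt n/\varsigma_n)^{1/k}$. The following limits hold in law, with the field sampled at random.*

*(a) Started from $\mu$ conditioned on $|X-x_0|\le b_n^{-1/2}$, the process $X_n$ converges to the solution of $\dot x=Z+\kappa x-x^k$ with $x(0)=x_0$.*

*(b) If $\kappa=0$, then $X\to Z^{1/k}$ under $\mu$, and $t_{\rm rel}/T_n\to k^{-1}|Z|^{-(k-1)/k}$.*

*(c) If $k=3$ and $\kappa>0$, then $r_n^{-1}\log t_{\rm rel}$ converges to a function of $Z$ that is positive exactly when $|Z|<2(\kappa/3)^{3/2}$.*

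| Regime ($\kappa=0$) | Size of $M$ | Thermal fluctuations of $M$ | $t_{\rm rel}$ | Speed $r_n$ |
|---|---|---|---|---|
| critical curve | $n^{5/6}$ | $n^{2/3}$ | $n^{1/3}$ | $n^{1/3}$ |
| tri-critical point | $n^{9/10}$ | $n^{7/10}$ | $n^{2/5}$ | $n^{2/5}$ |

*Table 1. Orders of magnitude at the scale of the disorder.*

## 3 Expansion of the free energy

### 3.1 Splitting of the interaction

We write $\beta=\beta_0+\alpha$ and introduce a shift $\omega$, as follows.

- In Setting I, fix a small $\tau>0$ and restrict to $|\beta-\beta_u|\le\tau$. Set $\alpha=2\tau$ and $\omega=d$.
- In Setting II, restrict to $d\beta\in[\frac12,2]$. Set $\alpha=\beta$ and $\omega=\varepsilon d$.

In both cases let
$$\lambda=\alpha(d+\omega),\qquad K=\alpha(A+\omega I)\Pi\ge0 .$$
For $g\in\mathbb R^n$ define
$$\pi_g(\sigma)\propto e^{\frac{\beta_0}2\sigma\cdot A\sigma+g\cdot\sigma},\qquad \nu^g(\sigma)\propto e^{\frac12\sigma\cdot K\sigma}\pi_g(\sigma).$$
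Since $\beta A=\beta_0A+K+\lambda\mathbf 1\mathbf 1^{\mathsf T}/n-\alpha\omega I$, we have $\nu_y=\nu^{h+\lambda y\mathbf 1}$. Let $m(g)$ and $\Sigma(g)$ be the mean vector and covariance matrix of $\pi_g$. Let $\mathfrak m(g)$ be the mean vector of $\nu^g$.

In Setting II, $\pi_g$ is a product measure. In Setting I, put $\theta=\tanh\beta_0$, so that $1-(d-1)\theta\asymp\tau$. The map $\varphi(x)=\operatorname{artanh}(\theta\tanh x)$ satisfies $0<\varphi'\le\theta$ and $|\varphi''|\le2\theta$.

By [We, ZLB], $\operatorname{artanh}m_i(g)$ is the value at the root of the recursion
$$x_v=g_v+\sum_{w\text{ child of }v}\varphi(x_w)$$
on the tree of self-avoiding walks from $i$. Leaves that close a cycle are pinned at $\pm\infty$, by a rule independent of $g$ and $\beta_0$. Differentiation gives
$$\Sigma_{ij}=(1-m_i^2)\sum_{\text{self-avoiding walks }i\to j}\ \prod_{v\ne\text{root}}\varphi'(x_v).\tag{3.1}$$
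Hence $0\le\Sigma\le\mathsf G$ entrywise, where
$$\mathsf G=(1-\theta^2)\big((1+(d-1)\theta^2)I-\theta A\big)^{-1}$$
is the generating function of non-backtracking walks. Note that $\|\mathsf G\|_p\le C/\tau$ for all $p$, and that $\|\mathsf G\Pi\|_2\le1/(\theta\gamma)$.

**Lemma 3.1 (Infrared bound).** *In Setting I there is $C_1=C_1(d,\gamma)$ such that, for small $\tau$ and $n\ge n_0(\tau)$,*
$$\sup_{g\in\mathbb R^n}\|\Pi\Sigma(g)\Pi\|_2\le C_1 .$$

*Proof.* We first prove the bound in the Bethe approximation. The equations
$$x_{i\to j}=g_i+\sum_{l\sim i,\,l\ne j}\varphi(x_{l\to i})$$
define a contraction in the sup norm, so they have a unique solution. Put
$$\tilde m_i=\tanh\Big(g_i+\sum_{l\sim i}\varphi(x_{l\to i})\Big),\qquad v_i=1-\tilde m_i^2,\qquad\tilde\Sigma=\partial\tilde m/\partial g .$$

For an edge $e=ij$, consider the two-spin law proportional to $\exp(\beta_0\sigma\sigma'+x_{i\to j}\sigma+x_{j\to i}\sigma')$. Its means are $\tilde m_i$ and $\tilde m_j$. Let $\Sigma_e$ be its covariance matrix and $\rho$ its correlation coefficient. We have
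$$g_i=\sum_{j\sim i}x_{i\to j}-(d-1)\operatorname{artanh}\tilde m_i,\qquad \frac{\partial(\tilde m_i,\tilde m_j)}{\partial(x_{i\to j},x_{j\to i})}=\Sigma_e ,$$
where the Jacobian is that of the two-spin law. Differentiating the first identity gives $u\cdot\tilde\Sigma^{-1}u=\sum_eQ_e$. Here, with $w=u_i/\sqrt{v_i}$ and $w'=u_j/\sqrt{v_j}$,
$$\begin{aligned}Q_e&=\frac{w^2+w'^2-2\rho ww'}{1-\rho^2}-\frac{d-1}d(w^2+w'^2)\\&=\frac{1-(d-1)\rho}{d(1+\rho)}(w^2+w'^2)+\frac{\rho}{1-\rho^2}(w-w')^2 .\end{aligned}$$

The conditional mean of either spin given the other is affine, with slope in $[0,\theta]$. Thus $0\le\rho\sqrt{v_iv_j}\le\theta\min(v_i,v_j)$. It follows that $t=1-(d-1)\rho$ lies in $[0,1]$ and that $|\sqrt{v_i}-\sqrt{v_j}|\le t$. Consequently
$$(u_i-u_j)^2\le2(w-w')^2+2tw'^2\le6t(w^2+w'^2)+2(1-t)(w-w')^2\le12d\,Q_e .$$
So $\tilde\Sigma^{-1}\ge(dI-A)/(12d)$, and therefore $\|\Pi\tilde\Sigma\Pi\|_2\le12d/\gamma$.

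It remains to compare $\Sigma$ with $\tilde\Sigma$. The matrix $\tilde\Sigma$ is given by (3.1) on the tree of non-backtracking walks, so $|\Sigma-\tilde\Sigma|\le\mathsf G$ entrywise. Let $\mathcal B$ be the set of vertices with a cycle in their $(2r+1)$-neighborhood, and put $\bar\rho=(d-1)\theta<1$.

For $i\notin\mathcal B$ the two trees agree to depth $2r$. Their values at depth at most $r$ therefore differ by $O(\bar\rho^{\,r})$, and
$$\sum_j|\Sigma_{ij}-\tilde\Sigma_{ij}|\le C\bar\rho^{\,r}\sum_{\ell\le r}(\ell+1)\bar\rho^{\,\ell}+C\sum_{\ell>r}\bar\rho^{\,\ell}.$$
This is at most $1$ for a suitable $r=r(\tau)$. By symmetry, the block of $\Sigma-\tilde\Sigma$ indexed by $\mathcal B^c\times\mathcal B^c$ has norm at most $1$. The remaining entries contribute at most
$$2\|1_{\mathcal B}\mathsf G\|_2\le2\|\mathsf G\Pi\|_2+2\|\mathsf G\|_2\sqrt{|\mathcal B|/n}\le2/(\theta\gamma)+o(1).\qquad\square$$

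Let $\mathcal P=\{p:\frac1{200}\le\frac1p\le\frac{199}{200}\}$. In Setting I, $\|\Pi\Sigma\|_2^2\le\|\Sigma\|_2\|\Pi\Sigma\Pi\|_2\le C/\tau$, which gives $\|K\Sigma\|_2\le C\sqrt\tau$. In Setting II, $\|K\Sigma\|_2\le4\varepsilon$. In both settings $\|K\Sigma\|_1$ and $\|K\Sigma\|_\infty$ are bounded independently of $\tau$ and $\varepsilon$. By the Riesz–Thorin theorem, for $\tau$ or $\varepsilon$ small,
$$\|K\Sigma(g)\|_p\le\tfrac12\qquad\text{for all }g\in\mathbb R^n,\ p\in\mathcal P.\tag{3.2}$$
From now on $\tau$ is fixed, and constants may depend on it.

### 3.2 Log-Sobolev inequality and smoothness

**Lemma 3.2.** *Uniformly in $g$, we have $\operatorname{Ent}_{\nu^g}(F^2)\le C\,\mathcal D_{\nu^g}(F)$.*

*Proof.* We show that if all $\pi_g$ satisfy this inequality with constant $C_0$, and $K^{1/2}\Sigma(g)K^{1/2}\le\frac12$ for all $g$, then all $\nu^g$ satisfy it with constant $2C_0$.

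By the Gaussian integral formula, $\nu^g$ is a mixture of the measures $\pi_{g+K^{1/2}w}$. The potential of $w\in\mathbb R^n$ has Hessian $I-K^{1/2}\Sigma K^{1/2}\ge\frac12$. The Bakry–Émery criterion, applied to $H(w)=\pi_{g+K^{1/2}w}(F^2)^{1/2}$, gives $\operatorname{Ent}(H^2)\le4E|\nabla H|^2$.

Under any $\pi_g$, the centered logarithmic moment generating function of $v\cdot K^{1/2}\sigma$ is at most $|v|^2/4$. The entropy inequality then yields
$$|K^{1/2}\operatorname{Cov}_\pi(F^2,\sigma)|^2\le\pi(F^2)\operatorname{Ent}_\pi(F^2),$$
that is, $4|\nabla H|^2\le\operatorname{Ent}_\pi(F^2)$. Hence $\operatorname{Ent}_{\nu^g}(F^2)\le2E\operatorname{Ent}_\pi(F^2)\le2C_0\mathcal D_{\nu^g}(F)$.

Product measures satisfy the inequality with a universal constant. In Setting I we reach $\pi_g$ from a product measure by a bounded number of steps of the above type. Each step uses the matrix $\alpha'(A+dI)$, with $\alpha'$ a small multiple of $\tau$. A last step, using (3.2), gives $\nu^g$. $\square$

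The Poincaré inequality follows. Together with Herbst's argument, it gives, for all real $y$ and $\xi$,
$$\log\nu_y\big(e^{\xi(F-\nu_yF)}\big)\le Cn\xi^2|F|_1^2,\qquad|\nu_y(F)-\nu_0(F)|\le Cn|y||F|_1.\tag{3.3}$$
For the second bound we used $\partial_y\nu_y(F)=\lambda\operatorname{Cov}_{\nu_y}(F,M)$.

**Lemma 3.3.** *Let $1\le j\le8$, and let $p,p_1,\dots,p_j\in\mathcal P$ satisfy $1/p=\sum_l1/p_l$. Uniformly in $g$,*
$$\|D^j\mathfrak m(g)[v_1,\dots,v_j]\|_p\le C\prod_l\|v_l\|_{p_l}.$$
*In Setting I, any direction may be replaced by $\partial_\beta$, which counts as a vector with exponent $200$ and norm $n^{1/200}$. In Setting II, $C$ is an absolute constant.*

*Proof.* We first prove the bound for $m$. It is immediate in Setting II.

In Setting I, allow complex perturbations of $\beta_0$ and of each $g_v$, of size at most $\delta^2$. On the strip $|\operatorname{Im}x|\le\delta$ we have $|\operatorname{Im}\varphi(x)|\le\theta\delta+C\delta^2$. Since $(d-1)\theta<1$, the tree recursion preserves this strip for small $\delta$, and the root stays in a strip of twice the width. Cauchy's formula now bounds $\partial_\beta^aD^jm[v_1,\dots,v_j]$ in $\ell^\infty$ by $C\prod_l\|v_l\|_\infty$.

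The form $v_0\cdot\partial_\beta^aD^jm[v_1,\dots,v_j]$ is symmetric in $v_0,\dots,v_j$. It is thus bounded when any one argument is in $\ell^1$ and the others are in $\ell^\infty$. Multilinear interpolation gives the claim for $m$.

Next, consider the Langevin dynamics of the mixing variable in Lemma 3.2. In terms of $\psi=g+K^{1/2}w$ it reads
$$d\psi=\big(g-\psi+Km(\psi)\big)dt+\sqrt{2K}\,d\mathsf W,\qquad\psi_0=g,\tag{3.4}$$
where $\mathsf W$ is a Brownian motion. By (3.2), this dynamics contracts at rate $\frac12$ in $\ell^2$, and $\mathfrak m(g)=\lim_{t\to\infty}Em(\psi_t)$.

Any derivative $\chi$ of $\psi_t$ in the parameters solves $\dot\chi=-\chi+K\Sigma(\psi)\chi+\mathsf R$. The source $\mathsf R$ involves only the given directions, derivatives of $m$, and lower derivatives of $\psi$. By (3.2),
$$\sup_t\|\chi_t\|_p\le\|\chi_0\|_p+2\sup_t\|\mathsf R_t\|_p .$$
Induction on $j$ gives the asserted bounds for $\psi_t$ and $m(\psi_t)$, uniformly in $t$ and in the noise. They pass to the limit by the Arzelà–Ascoli theorem, using one more derivative at fixed $n$. $\square$

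By (2.1) and Hölder's inequality, the derivatives of $V'$ of order $1$ to $8$ in $(y,B)$, and in Setting I also in $\beta$, are bounded. Taking one direction equal to a coordinate vector gives $|\partial_{h_i}V^{(j)}|\le Cn^{-1+j/200}$. By the bounded differences inequality,
$$\mathbb P\big(|V^{(j)}(y)-\bar V^{(j)}(y)|>n^{-0.42}\big)\le2e^{-cn^{0.1}},\qquad1\le j\le6.\tag{3.5}$$

### 3.3 Proof of Theorems 2.2 and 2.3

*Proof of Theorem 2.2.* **Step 1: the pure model.** Let $B=0$ and $\beta<\beta_u$, and let $\varphi$ now be defined with $\beta$ in place of $\beta_0$. For $x\in\mathbb R$ put
$$H(x)=x-(d-1)\varphi(x),\qquad y(x)=\tanh(x+\varphi(x))+H(x)/\lambda .$$
Tilt the joint law of $(\sigma,y)$ by $e^{nH(x)y}$. Then $\sigma$ follows the Ising measure in the uniform field $H(x)$, and $y$ is $M/n+H(x)/\lambda$ plus a small centered Gaussian. By the tree recursion and (3.1), $y$ concentrates at $y(x)$.

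Integration by parts shows that $V'(y)$ has mean $H(x)$ under the tilted law. Since $V''$ is bounded, $V'(y(x))\to H(x)$. By the uniform bounds on derivatives, this convergence extends to $\beta\le\beta_u$ and holds for derivatives as well.

At $\beta=\beta_u$ we have $y'>0$, $H'(0)=0$, $H'''(0)>0$ and $\partial_\beta H'(0)<0$. Moreover $H(x)>0$ for $x>0$. Hence, in the limit,
$$V''(0)=0,\qquad\partial_\beta V''(0)<0,\qquad V''''(0)>0,\qquad V'>0\text{ on }(0,\infty).$$

**Step 2: perturbation.** Using the uniform bounds again, we find $\delta,\delta',c>0$ such that, for $|\beta-\beta_u|\le\delta'$ and $B\le\delta'$,
$$\partial_\beta\bar V''(0)\le-c,\qquad\bar V''''\ge c\text{ on }[-\delta,\delta],\qquad\bar V'\ge c\text{ on }[\delta,2].\tag{3.6}$$
If $B$ is small enough, $\bar V''(0)$ has opposite signs at $\beta_u\pm\delta'$. Let $\beta_n$ be its unique zero in between. As $\bar V'$ is odd, (a) follows.

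**Step 3: convergence.** We claim that $\bar V'(y)$ converges for fixed parameters. Let $\mathsf N$ be the unsigned incidence matrix, so that $\mathsf N\mathsf N^{\mathsf T}=A+dI$. The noise in (3.4) can be realized as $\sqrt{2\alpha}\,\Pi\mathsf N\,d\mathsf W$, with independent Brownian motions on the edges.

We make three approximations. We stop (3.4) at a large time, replace it by an Euler scheme, and truncate the tree recursion for $m$ at a large depth. Each has an arbitrarily small error in the norm $(E\|\cdot\|_2^2/n)^{1/2}$, uniformly in $n$.

Every Euler step now consists of local Lipschitz operations and the subtraction of spatial averages. A spatial average of a local function of i.i.d. variables converges in $L^2$ to its expectation on the $d$-regular tree. By induction on the steps, all the averages converge to constants. This proves the claim.

So $\bar V'$ converges, with its derivatives, to a function $V_\infty'$ that satisfies (3.6). Hence $\beta_n$ converges to the zero $\beta_c$ of $V_\infty''(0)$. By (3.6) and (2.1), the minimizers of $V_\infty$ are $0$ for $\beta\le\beta_c$, and $\pm m_*$ with $m_*\asymp(\beta-\beta_c)^{1/2}$ for $\beta>\beta_c$. By (3.5), $y$ and $M/n$ concentrate near these minimizers.

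**Step 4: $\beta_c>\beta_u$.** Apply (3.1) to $\mu$ in an additional uniform field $H$. Along a walk, the value $x_v$ is $h_v$ plus a function of fields at vertices not yet visited. Integrating the fields in the order of the walk bounds the expected product by $\bar\theta^{\,\ell}$, where $\ell$ is the length and
$$\bar\theta=\sup_x\mathbb E\varphi'(x+h_1)<\tanh\beta .$$
For $\beta$ slightly above $\beta_u$ we still have $(d-1)\bar\theta<1$. The averaged susceptibility is then bounded, so the averaged magnetization per site is $O(H)$. This forces $m_*=0$. $\square$

*Proof of Theorem 2.3.* From (3.4) and $\|K\|_2\le4\varepsilon$ we get
$$\|\mathfrak m(g)-\tanh g\|_2\le C\sqrt{\varepsilon n}.\tag{3.7}$$
By Lemma 3.3, as $\varepsilon\to0$ the function $\bar V'$ and its first five derivatives are therefore uniformly close to those of
$$V_{\rm CW}'(y)=\lambda\Big(y-\frac{\sinh2\lambda y}{\cosh2\lambda y+\cosh2B}\Big),\qquad\lambda=(1+\varepsilon)d\beta .$$
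One computes
$$V_{\rm CW}''(0)=\lambda\Big(1-\frac{\lambda}{\cosh^2B}\Big),\qquad V_{\rm CW}''''(0)=\frac{2\lambda^4(1-3\tanh^2B)}{\cosh^2B}.$$
When $\lambda=\cosh^2B$, the function $V_{\rm CW}'(y)$ is a smooth positive function times
$$\sum_{j\ge1}(2j-\cosh2B)\frac{(2\lambda y)^{2j+1}}{(2j+1)!}.$$
For $B<B_{\rm tc}$ all the coefficients are positive. At $B_{\rm tc}$ only the first one vanishes.

Part (a) now follows from the intermediate value theorem in $\lambda$. For (b), apply the Poincaré–Miranda theorem to $(\bar V''(0),\bar V''''(0))$ on a small rectangle around $(1,B_{\rm tc})$, in the coordinates $(\lambda/\cosh^2B,\,B)$. $\square$

### 3.4 Proof of Theorem 2.4

Let $S(h)=\nu_0(M)=n\zeta_n/\lambda$, which is centered by symmetry. Its gradient is $u=D\mathfrak m(h)[\mathbf 1]$, that is, $u_i=\operatorname{Cov}_{\nu_0}(\sigma_i,M)$. Tilting by a single spin gives
$$S(h+te_i)-S(h)=\frac{u_i\tanh t}{1+\mathfrak m_i\tanh t},\qquad u_i(h+te_i)=\frac{u_i}{(\cosh t+\mathfrak m_i\sinh t)^2}.\tag{3.8}$$
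Since $\|u\|_2\le C\sqrt n$, the Efron–Stein inequality yields $\operatorname{Var}S\le Cn$.

For the lower bound, use (3.8) with base point $h_i=0$. It gives
$$\mathbb E[h_iS]=\mathbb E[h_1^2]\,\mathbb E[u_iw_i],$$
with weights $w_i\in[c,C]$ that satisfy $w_i=1+O(B)$. We claim that $\sum_i\mathbb E[u_iw_i]\ge cn$.

- In Setting I, $\bar V''(0)=0$ means that $\sum_i\mathbb Eu_i=n/\lambda$. Also $\|u\|_1\le Cn$, so the claim holds after decreasing $B_0$.
- In Setting II, (3.7) and the bound on $D^2\mathfrak m[\mathbf 1,\mathbf 1]$ give $\|u-\cosh^{-2}(B_n)\mathbf 1\|_2\le C\varepsilon^{1/4}\sqrt n$. The claim follows for small $\varepsilon$.

Bessel's inequality now gives $\operatorname{Var}S\ge cn$.

For normality we use [Ch, Theorem 2.2]. Let $h'$ be an independent copy of $h$. Let $h^J$ equal $h'$ on $J$ and $h$ elsewhere. Put
$$\Delta_j(h^J)=S(h^J)-S(h^{J\cup\{j\}}),\qquad\mathsf T_J=\sum_{j\notin J}\Delta_j(h)\Delta_j(h^J).$$
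That theorem bounds the Wasserstein distance between $Z_n$ and $Z$ by
$$\frac1{2\operatorname{Var}S}\sum_{J\subsetneq[n]}\frac{(\operatorname{Var}\mathsf T_J)^{1/2}}{\binom n{|J|}(n-|J|)}+\frac{\sum_j\mathbb E|\Delta_j(h)|^3}{2(\operatorname{Var}S)^{3/2}} .$$
With $\delta=1/200$, Lemma 3.3 gives
$$\|u\|_\infty\le Cn^\delta,\qquad\|\partial_{h_l}\mathfrak m\|_1\le Cn^\delta,\qquad\|\partial_{h_l}u\|_1\le Cn^{2\delta}.$$
By (3.8), every partial derivative of $\mathsf T_J$ is then $O(n^{3\delta})$, so $\operatorname{Var}\mathsf T_J\le Cn^{1+6\delta}$. The distance is thus $O(n^{-1/2+3\delta}\log n)$. $\square$

### 3.5 The rescaled potential

In Setting I, differentiating (3.8) in $\beta$ and using Lemma 3.3 with Efron–Stein gives $\mathbb E(\partial_\beta S)^2\le Cn$. So moving from $\beta_n$ to $\beta$ changes $V'(0)$ by $o(n^{-1/2})$ in probability.

From now on the inverse temperature is $\beta$, and we write $b,r,T$ for $b_n,r_n,T_n$. Fix a sequence $o_n\to0$ that decreases slowly enough. Let $\Omega_n$ be the set of fields such that

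- $|V^{(j)}(0)-\bar V^{(j)}(0)|\le n^{-0.42}$ for $2\le j\le6$;
- $|V'-\bar V'|\le o_n$ on $[-2,2]$;
- $\sqrt n\,|V'(0)+\zeta_n|\le o_n$ and $|s-\bar s|\le o_n$.

By (3.5), the preceding remark and Lemma A.2, $\mathbb P(\Omega_n)\to1$. For the rest of the paper, fix fields in $\Omega_n$ with $z_n\to z$. The variable $by$ has density proportional to $e^{-rU_n}$, where
$$U_n(x)=\frac nr\big(V(x/b)-V(0)\big).$$

**Proposition 3.4.** *The functions $U_n$ converge to $U$ in $C^2_{\rm loc}$. Moreover, there is $x_1$ such that $\operatorname{sgn}(x)U_n'(x)\ge1$ for $|x|\ge x_1$.*

*Proof.* Expand $U_n'(x)=b^kV'(x/b)/a_n$ to order $k$. The remainder is $O(|x|^{k+1}/b)$. The constant term tends to $-z$, the linear coefficient to $-\kappa$, and the leading coefficient to $1$. The other coefficients vanish in the limit, because $b^{k-1}\le Cn^{2/5}$. The same expansion applies to $U_n''$.

The expansion also gives the second claim for $|x|\le\delta b$, with $\delta$ small. For $\delta\le|y|\le2$ use Definition 2.1. For $|y|\ge2$ use (2.1). $\square$

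## 4 Projection on the slow mode and moderate deviations at criticality

### 4.1 The corrector

The drift of $M$ is a sum of local functions and is not determined by $M$. We therefore replace $M$ by an observable whose drift closes, up to a small error.

The rates of $L_y$ are
$$c_i^y=c_i\exp\big(-\lambda\sigma_i(y-M/n)-\lambda/n\big).$$
In particular $\mathcal E\asymp\mathcal D_\mu$, and $\mathcal E_y\asymp\mathcal D_{\nu_y}$ for $|y|\le1$. The Hellinger affinity of two Gaussians gives the exact relation
$$\int\mathcal E_y(F,F')\,p(y)\,dy=e^{-\lambda/(2n)}\mathcal E(F,F').\tag{4.1}$$

By Lemma 3.2, $L_0$ has a spectral gap of order one, so $s\le C$. Also $s\ge\operatorname{Var}_{\nu_0}(M)^2/(n\mathcal E_0(M))$, and $\mathbb E\operatorname{Var}_{\nu_0}(M)=n(1/\lambda+o(1))$ because $\bar V''(0)\to0$. Hence $\bar s\asymp1$.

For $R\ge1$ define
$$\Phi=\int_0^RP_tM\,dt,\qquad W_y=M+L_y\Phi,\qquad q=\frac12\sum_ic_i(\nabla_i\Phi)^2,\qquad s_R=\frac{\mathcal E_0(\Phi)}n .$$
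Then $W_0=P_RM$. By the spectral theorem there is $e_R=e^{-cR}$ such that
$$|s_R-s|\le Ce_R,\qquad\mathcal E_0(W_0)\le Cne_R^2.\tag{4.2}$$
Constants that depend on $R$ carry a subscript. Lemma A.1 bounds $|\cdot|_1$ and $|\cdot|_2$ of both $\Phi$ and $W_0$ by $C_R$. As $c_i^y=c_i^0e^{-\lambda y\sigma_i}$, it follows that $|q|_1\le C_R$, and that $|W_y-W_0|_1\le C_R|y|$ for $|y|\le1$.

**Lemma 4.1.** *There is $\delta_R>0$ such that, for $|y|,|\xi|\le\delta_R$:*

*(a) $\mathcal E_y(\Phi)=n(\bar s+O(e_R))$ and $\mathcal E_y(W_y)\le Cne_R^2$;*

*(b) $\partial_y\nu_y(\Phi)=\lambda n(\bar s+O(e_R))$;*

*(c) $\log\nu_y\big(e^{\xi(W_y-\nu_yW_y)}\big)\le Cne_R^2\xi^2$.*

*Proof.* Let $w=\sum_i(\nabla_iW_0)^2$. Then $|w|_1\le C_R$ and $\nu_0(w)\le Cne_R^2$. Moreover,
$$\sum_i(\nabla_iW_y)^2\le2w+C_Rny^2 .$$
Part (a) follows from (4.2) and (3.3), applied to $w$ and to $\frac12\sum_ic_i^0(\nabla_i\Phi)^2$.

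For any $F$, the definition of $W_y$ gives
$$\operatorname{Cov}_{\nu_y}(F,M)=\mathcal E_y(F,\Phi)+\operatorname{Cov}_{\nu_y}(F,W_y).\tag{4.3}$$
Take $F=\Phi$ and use (a) with the Poincaré inequality. This proves (b).

For (c), let $\hat\nu\propto e^{\xi W_y}\nu_y$, and let $\mathcal H$ be its relative entropy with respect to $\nu_y$. Lemma 3.2 gives
$$\mathcal H\le C\xi^2\,\hat\nu\Big(\sum_i(\nabla_iW_y)^2\Big).$$
In particular $\mathcal H\le C_Rn\xi^2$. By (3.3) and the entropy inequality,
$$\hat\nu(w)\le\nu_y(w)+C_R\sqrt{n\mathcal H}\le Cne_R^2 ,$$
provided $\delta_R$ is small. Substituting back gives $\mathcal H\le Cne_R^2\xi^2$. Herbst's argument concludes the proof. $\square$

### 4.2 Compact containment and replacement of the drift

Fix a time horizon $t_0$ and a large $\Lambda$. Put $Y=b(\Phi-\nu_0\Phi)/(\lambda n\bar s)$ and
$$\mathcal A=\big\{\sigma:\ |X|\le\Lambda,\ \ |X-Y|\le C_2\Lambda e_R,\ \ |q/n-s_R|\le b^{-1/2}\big\}.$$
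Let $\mathsf G_n$ be the event that the process stays in $\mathcal A$ until time $Tt_0$. We write $\mathbb P_\mu$ for the law of the stationary process.

**Lemma 4.2.** *For a suitable $C_2$, independent of $R$ and $\Lambda$,*
$$\limsup_nr^{-1}\log\mathbb P_\mu(\mathsf G_n^c)\le-\Lambda+C.$$

*Proof.* By Proposition 3.4, $|by|\le\Lambda-1$ except with probability $e^{-r(\Lambda-C)}$. By (3.3) and the definition of $y$, the inequalities
$$|M/n-y|\le b^{-3/2},\qquad|\Phi-\nu_y\Phi|\le nb^{-3/2},\qquad|q-\nu_yq|\le\tfrac12nb^{-1/2}$$
fail with probability $O(\exp(-c_Rnb^{-3}))$. Note that $nb^{-3}\gg r$.

On the remaining event, Lemma 4.1(b) gives $|X-Y|\le C\Lambda e_R+o(1)$. Since $z_n$ is bounded, $\nu_0(|M|)=O(nb^{-k}+\sqrt n)$. Comparing $c_i$ with $c_i^0$ and using (3.3), we get $|\nu_yq/n-s_R|\le C_R\Lambda/b$. Hence $\mu(\mathcal A^c)\le e^{-r(\Lambda-C)}$.

By stationarity, $\mathbb P_\mu(\mathsf G_n^c)\le(1+CnTt_0)\mu(\mathcal A^c)$. The prefactor is negligible because $r\ge cn^{1/3}$. $\square$

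Define
$$\Psi=e^{-\lambda/(2n)}L\Phi+\frac n\lambda E[V'(y)\mid\sigma],\qquad J(t)=\frac b{\lambda n\bar s}\int_0^{Tt}\Psi(\sigma(t'))\,dt' .$$

**Lemma 4.3.** *For every $\delta>0$,*
$$\limsup_nr^{-1}\log\mathbb P_\mu\Big(\sup_{t\le t_0}|J(t)|>\delta,\ \mathsf G_n\Big)\le-\frac{c\delta^2}{t_0e_R^2}.$$

*Proof.* Let $f$ be a probability density with respect to $\mu$. Since $E[y\mid\sigma]=M/n$, (2.1) gives
$$\int\operatorname{Cov}_{\nu_y}(f,M)\,p(y)\,dy=\frac n\lambda E[fV'(y)] .$$
Together with (4.1) and (4.3), this yields the identity
$$\mu(f\Psi)=\int\operatorname{Cov}_{\nu_y}(f,W_y)\,p(y)\,dy.\tag{4.4}$$

Suppose that $f$ is supported in $\mathcal A$, and let $\xi=\xi_n\to0$. We have $|W_y|\le C_Rne^{\lambda|y|}$, and $y-M/n$ has Gaussian tails. So the region $|y|>\delta_R$ contributes $O(e^{-c_Rn})$ to (4.4).

By Lemma 3.2 there is a constant $\rho>0$ such that $\rho\int\operatorname{Ent}_{\nu_y}(f)\,p(y)\,dy\le\mathcal E(\sqrt f)$. For $|y|\le\delta_R$, the entropy inequality and Lemma 4.1(c) give
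$$\xi\operatorname{Cov}_{\nu_y}(f,W_y)\le\rho\operatorname{Ent}_{\nu_y}(f)+Cne_R^2\xi^2\,\nu_y(f).$$
Therefore
$$\xi\mu(f\Psi)-\mathcal E(\sqrt f)\le Cne_R^2\xi^2+O(e^{-c_Rn}).$$
This bounds the top eigenvalue of $L+\xi\Psi$ with killing outside $\mathcal A$.

Take $\xi=\vartheta rb/(\lambda n\bar s)=O(b^{-k})$, with $\vartheta\in\mathbb R$ fixed. Since
$$rT=\lambda^2\bar s\,n/b^2,\tag{4.5}$$
the Feynman–Kac formula gives, for $t\le t_0$,
$$\mathbb E_\mu\big[e^{\vartheta rJ(t)};\mathsf G_n\big]\le\exp\big(Ct_0e_R^2\vartheta^2r+o(1)\big).$$
Apply Chebyshev's inequality and optimize in $\vartheta$. As $\Psi$ is bounded by a polynomial in $n$, a union bound over polynomially many times controls the supremum. $\square$

### 4.3 Proof of Theorem 2.5

By the Cauchy–Schwarz inequality, any event has probability at most $e^{Cr}\mathbb P_\mu(\cdot)^{1/2}$ under the given initial law. So Lemmas 4.2 and 4.3 remain valid, with different constants.

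Let $N$ be the martingale part of $Y(\sigma(Tt))$, and set
$$\Xi(t)=X_n(t)-X_n(0)+\int_0^tU'(X_n(t'))\,dt' .$$
Since $V'''$ is bounded, $E[V'(y)\mid\sigma]=V'(M/n)+O(1/n)$. By the definitions of $\Psi$ and $T$, and by Proposition 3.4, on $\mathsf G_n$ we have
$$\Xi=N+(1+o(1))J+O(\Lambda e_R)+o(1)\qquad\text{uniformly on }[0,t_0].\tag{4.6}$$

In $\mathcal A$, the predictable quadratic variation of $N$ grows at rate
$$\frac{2Tb^2q}{(\lambda n\bar s)^2}=\frac2r\cdot\frac{s_R}{\bar s}\,(1+o(1)),$$
by (4.5). The jumps of $rN$ are at most $C_Rb^{-k}$.

Let $\tilde N=(\bar s/s_R)^{1/2}N$ until the exit from $\mathcal A$. Afterwards, continue $\tilde N$ by an independent Brownian motion of variance $2/r$ per unit time. For any step function $\phi$, the exponential martingale gives
$$r^{-1}\log E\Big[e^{r\int_0^{t_0}\phi\,d\tilde N}\,\Big|\,\sigma(0)\Big]\longrightarrow\int_0^{t_0}\phi^2\,dt ,$$
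uniformly in $\sigma(0)$. The Gärtner–Ellis theorem gives the finite-dimensional LDPs, and Doob's inequality for the same martingale gives exponential tightness. Thus $(X_n(0),\tilde N)$ satisfies the LDP in the uniform topology, with good rate function
$$(x_0,w)\mapsto I_0(x_0)+\frac14\int_0^{t_0}\dot w^2\,dt .$$
This rate function does not depend on $\Lambda$ or $R$.

Now let $\Lambda\to\infty$, with $R=R(\Lambda)$ chosen so that $\Lambda e_R\to0$. By (4.2), (4.6) and Lemmas 4.2 and 4.3, the pairs $(X_n(0),\tilde N)$ are exponentially good approximations of $(X_n(0),\Xi)$. The latter therefore satisfies the same LDP [DZ, Theorem 4.2.16].

Since $U''$ is bounded below and $U'$ is locally Lipschitz, the equation
$$x=x_0-\int_0^\cdot U'(x)\,dt+w$$
has a unique solution, which is continuous in $(x_0,w)$ for the uniform norm. The contraction principle proves (a) on $[0,t_0]$. The projective limit in $t_0$ gives the LDP in the locally uniform topology, and hence in the Skorokhod topology.

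The same estimates show that $\Xi\to0$ in probability, without any LDP for $X_n(0)$. This gives (b). $\square$

## 5 Equilibrium fluctuations and relaxation time

We prove Theorem 2.6. Let $Q\propto e^{-rU_n}$ be the law of $by$.

*Part (a).* The difference $X-by$ is Gaussian with variance $b^2/(\lambda n)=o(1/r)$. It is negligible both for the LDP and for the central limit theorem. The claims follow from Proposition 3.4 and Laplace's method, with $x_n$ the minimizer of $U_n$.

*Reduction to one dimension.* For a function $f$ of the spins, put $F(x)=\nu_{x/b}(f)$. Lemma 3.2 gives
$$\operatorname{Var}_\mu f\le C\mathcal E(f)+\operatorname{Var}_QF.\tag{5.1}$$
Write $y=x/b$, so that $F'(x)=\lambda b^{-1}\operatorname{Cov}_{\nu_y}(f,M)$. The Poincaré inequality, (4.3), Lemma 4.1(a) and (4.5) yield
$$F'(x)^2\le CrT\,\mathcal D_{\nu_y}(f)\quad\text{for all }x,\tag{5.2}$$
$$F'(x)^2\le(1+Ce_R)\,rT\,\mathcal E_y(f)\quad\text{for bounded }x.\tag{5.3}$$
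We also use Hardy's inequality [Mu]. If $F(x_0)=0$, then
$$\int_{x_0}^\infty F^2dQ\le4\mathsf H\int_{x_0}^\infty F'^2dQ,\qquad\mathsf H=\sup_{x>x_0}\int_x^\infty e^{-rU_n}\int_{x_0}^xe^{rU_n},\tag{5.4}$$
and the same holds to the left of $x_0$.

*Part (b).* Let $\mathcal I$ be a short interval centered at $x_*$, and let $\bar F$ be the $Q$-average of $F$ on $\mathcal I$. By uniform convexity,
$$\int_{\mathcal I}(F-\bar F)^2dQ\le\frac1{r\min_{\mathcal I}U_n''}\int_{\mathcal I}F'^2dQ .$$
Outside the middle half of $\mathcal I$ we have $|U_n'|\ge c$, so (5.4) holds there with $\mathsf H\le Cr^{-2}$. Apply it to $\chi(F-\bar F)$, where $\chi$ is a smooth cutoff equal to $0$ on the middle half and to $1$ outside $\mathcal I$. Using the previous display for the term with $\chi'$, we obtain
$$\int_{\mathcal I^c}(F-\bar F)^2dQ\le Cr^{-2}\int F'^2dQ .$$
Together with (5.1)–(5.3) and (4.1), this gives
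$$\limsup_n\frac{t_{\rm rel}}T\le\frac{1+Ce_R}{\min_{\mathcal I}U''}.$$
Let $R\to\infty$ and shrink $\mathcal I$ to obtain the upper bound.

For the lower bound we use the test function $\Phi$. By Lemma 4.2, $\mathcal E(\Phi)=\mu(q)=n(\bar s+O(e_R))$. By Lemma 4.1(b) and Laplace's method on $\mathcal I$,
$$\operatorname{Var}_\mu\Phi\ge\operatorname{Var}_Q\big(\nu_{x/b}(\Phi)\big)\ge(1-Ce_R)\frac{(\lambda n\bar s)^2}{b^2rU''(x_*)} .$$
By (4.5), the quotient is at least $(1-Ce_R)T/U''(x_*)$.

*Part (c).* Let $\mathsf D$ be the depth of the shallower well. Take $x_0$ in (5.4) to be a global minimizer of $U$. Proposition 3.4 gives $\mathsf H\le e^{r(\mathsf D+o(1))}$ on both sides of $x_0$. By (5.1) and (5.2), $t_{\rm rel}\le e^{r(\mathsf D+o(1))}$.

Conversely, let $x_s$ be the local maximum of $U$, and let $x_m$ be the shallower minimum. Take $f=1\{X\ge x_s\}$. By part (a),
$$\operatorname{Var}_\mu f\ge e^{-r(U(x_m)-\min U+o(1))},$$
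$$\mathcal E(f)\le Cn\,\mu\big(|X-x_s|\le2b/n\big)\le e^{-r(U(x_s)-\min U-o(1))}.$$
The quotient is at least $e^{r(\mathsf D-o(1))}$. $\square$

## A Appendix: regularity of the fast dynamics

**Lemma A.1.** *We have $|P_tM|_1+|P_tM|_2\le Ce^{Ct}$. Moreover, for every $F$,*
$$\sum_i\|D_iP_tF\|_\infty\le e^{Ct}\sum_i\|D_iF\|_\infty .$$

*Proof.* Write $L_0=\sum_j\hat c_jD_j$ with $\hat c_j=-2\sigma_jc_j^0$. Put $\varpi_{ij}=1\{i=j\text{ or }i\sim j\}+1/n$. This matrix has bounded row and column sums. From the form of the rates,
$$\|D_i\hat c_j\|_\infty\le C\varpi_{ij},\qquad\|D_lD_i\hat c_j\|_\infty\le C\varpi_{ij}\varpi_{lj}.$$
Let $E_i$ denote the uniform average over $\sigma_i$. The product rule $D_i(FF')=(E_iF)D_iF'+(D_iF)E_iF'$ gives
$$D_iL_0F=\sum_{j\ne i}(E_i\hat c_j)D_jD_iF+\sum_j(D_i\hat c_j)E_iD_jF .$$
The first sum is a Markov generator applied to $D_iF$, and its semigroup contracts the sup norm. Applying $D_l$ gives an identity of the same type for $D_lD_iF$.

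Set $u_i=\|D_iP_tF\|_\infty$ and $u_{il}=\|D_lD_iP_tF\|_\infty$. These satisfy the integrated form of
$$\dot u_i\le C\sum_j\varpi_{ij}u_j,\qquad\dot u_{il}\le C\sum_j\big(\varpi_{lj}u_{ij}+\varpi_{ij}u_{jl}+\varpi_{ij}\varpi_{lj}u_j\big).$$
Gronwall's lemma gives both claims. $\square$

**Lemma A.2.** *We have $s-\bar s\to0$ in probability.*

*Proof.* The bound (4.2) is uniform in the field, so it suffices to prove $\operatorname{Var}s_R\le C_R/n$. We have $ns_R=\nu_0(q^0)$, where $q^0=\frac12\sum_jc_j^0(\nabla_j\Phi)^2$.

Change $h_i$, and mark the new objects with a prime. Then $L_0'-L_0=(\hat c_i'-\hat c_i)D_i$. Duhamel's formula and Lemma A.1 give $\sum_j\|D_j(\Phi'-\Phi)\|_\infty\le C_R$. So $q^0$ changes by at most $C_R$ in the sup norm.

As in (3.8), the change of measure contributes at most $C|\operatorname{Cov}_{\nu_0}(\sigma_i,q^0)|$. The Poincaré inequality gives
$$\sum_i\operatorname{Cov}_{\nu_0}(\sigma_i,q^0)^2\le C\operatorname{Var}_{\nu_0}(q^0)\le C_Rn .$$
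The Efron–Stein inequality completes the proof. $\square$
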